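\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\allowdisplaybreaks

\title{Approximating Schatten Norms in an Insertion-Only Stream\\
Requires Nearly Quadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p>0$ be a real number that is not an even integer. We show that for every
$\alpha\ge2$, a one-pass algorithm that approximates the Schatten $p$-norm of an
$n\times n$ matrix within a factor $\alpha$ needs $n^2/(\alpha\log n)^{O_p(1)}$
bits of space. This holds when the entries lie in $\{-1,0,1\}$, or in $\{0,1\}$
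if $p<2$, and each entry is presented at most once. Storing the whole matrix is
therefore optimal up to polylogarithmic factors, even for a polylogarithmic
approximation.

The best previous bound in this model, due to Li and Woodruff (2016), was
$n^{1-g(\epsilon)}$ for a $(1+\epsilon)$-approximation, where $g(\epsilon)\to0$
as $\epsilon\to0$. A nearly quadratic bound was recently proved by Yang for
constant approximation factors, but only for streams with deletions. We obtain
the same lower bound for the energy of a graph, for every Ky-Fan norm including
the operator norm, and for several eigenvalue shrinkers and M-estimators.
\end{abstract}

\section{Introduction}
A data stream algorithm for an $n\times n$ matrix $A$ reads a sequence of updates
to the entries, keeps a short summary, and at the end estimates a function of
$A$. In the \emph{turnstile} model an entry may be increased and decreased many
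times. In the \emph{insertion-only} model, as defined in \cite{LW16}, each entry
is updated at most once, so the stream is a list of the non-zero entries in some
order. A lower bound in the second model also holds in the first. The converse
can fail badly. For example, the $\ell_p$-norm of a vector needs polynomial space
in turnstile streams when $p>2$, while a single counter computes it if each
coordinate arrives once.

We study functions of the singular values $\sigma_1\ge\dots\ge\sigma_n$ of $A$,
chiefly the Schatten $p$-norms $\|A\|_p=(\sum_i\sigma_i^p)^{1/p}$. The case $p=1$
is the nuclear norm, which for an adjacency matrix is called the energy of the
graph. For even integers $p$ there are linear sketches of dimension
$O(n^{2-4/p})$ \cite{LNW14a}. For all other $p>0$, Li and Woodruff \cite{LW16}
proved that a $(1+\epsilon)$-approximation needs $\Omega(n^{1-g(\epsilon)})$ bits
in the insertion-only model, where $g(\epsilon)\to0$ as $\epsilon\to0$. They
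raised two questions. Can the gap between this bound and the trivial quadratic
upper bound be closed? Is the problem still hard for large constant approximation
factors?

Their bound was later extended to row-order streams \cite{BCKLWY} and to several
passes \cite{AKSY,AN21}. These extensions use sparse matrices and are at most
linear in $n$. Recently Yang \cite{Yang} answered both questions for linear
sketches, showing that a constant-factor approximation needs dimension
$n^2/\poly(\log n)$ when $p$ is not an even integer. Using the lifting theorem of
Gribelyuk et al.\ \cite{GLWYZ} and the simulation theorem of Jiang, Liu and Yu
\cite{JLY}, Yang deduced a bound of $n^2/\poly(\log n)$ bits for turnstile
streams of large polynomial length \cite[Corollary 1.4]{Yang}. That simulation
adds polynomially many random matrices and then cancels them, so it does not
apply to insertion-only algorithms. To our knowledge, no superlinear bound was
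known in the insertion-only model.

\subsubsection*{Our Contributions}
We answer both questions in the insertion-only model, for every $p$ that is not
an even integer. An \emph{$\alpha$-approximation} to $F$ is a number in
$[F,\alpha F]$. Algorithms are randomized, make one pass, and succeed with
probability at least $2/3$.

\begin{theorem}[Schatten $p$-norms]\label{thm:main}
For every $p\in(0,\infty)\setminus2\Z$ there is a constant $C=C(p)$ such that for
all $n\ge2$ and $\alpha\ge2$, any insertion-only algorithm that outputs an
$\alpha$-approximation to $\|A\|_p$ for all $A\in\{-1,0,1\}^{n\times n}$ uses at
least
\[
\left\lfloor \frac{n^2}{(\alpha\log n)^{C}}\right\rfloor
\]
bits of space. If $p<2$, the same holds for $A\in\{0,1\}^{n\times n}$.
\end{theorem}

These matrices can be stored in $O(n^2)$ bits. Hence for every approximation
factor between $1$ and $\poly(\log n)$ the space complexity is $n^2$ up to
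polylogarithmic factors, and it is $n^{2-o(1)}$ whenever $\alpha=n^{o(1)}$. A
polynomial loss in $\alpha$ is necessary: the Frobenius norm gives an
$n^{|1/p-1/2|}$-approximation, and for $p=1$ there is an algorithm using
$\tilde O(n^2/\alpha^4)$ bits \cite{LW17}.

The bipartite graph with biadjacency matrix $A$ has energy $2\|A\|_1$, so the
bound holds for graph energy under edge insertions. Placing a hard instance of
dimension $\lfloor\sqrt z\rfloor$ in a corner gives a bound of
$z/(\alpha\log z)^{O_p(1)}$ for matrices with $\nnz(A)\le z\le n^2$ non-zero
entries. Thus Theorem 1 of \cite{LW16} is also improved under its promise
$\nnz(A)=O(n)$.

The method applies as well to the Ky-Fan norms $\|A\|_{F_K}=\sum_{i\le K}\sigma_i$.

\begin{theorem}[Ky-Fan norms]\label{thm:kyfan}
There is an absolute constant $C$ such that for all $n\ge2$, $\alpha\ge2$ and
$1\le K\le n$, any insertion-only algorithm that outputs an
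$\alpha$-approximation to $\|A\|_{F_K}$ for all $A\in\{-1,0,1\}^{n\times n}$ uses
at least $\lfloor n^2/(\alpha\log n)^C\rfloor$ bits of space.
\end{theorem}

Since $\sigma_1\le\|A\|_p\le n^{1/p}\sigma_1$, the case $K=1$ also gives an
insertion-only bound of $n^{2-O(1/p)}$ for even integers $p$.
Table~\ref{tab:results} compares our results with earlier work.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Model & Previous lower bound & Our lower bound\\
\hline
Schatten $p$ & insertion-only & $n^{1-g(\epsilon)}$, $\alpha=1+\epsilon$ \cite{LW16}
 & $n^2/(\alpha\log n)^{C}$\\
Schatten $p$, $\nnz(A)=O(n)$ & insertion-only
 & $n^{1-g(\epsilon)}$, $\alpha=1+\epsilon$ \cite{LW16} & $n/(\alpha\log n)^{C}$\\
Schatten $p$ & turnstile & $n^2/\poly(\log n)$, $\alpha=O(1)$ \cite{Yang}
 & $n^2/(\alpha\log n)^{C}$\\
Ky-Fan, any $K$ & insertion-only & $n^{1-g(\epsilon)}$, $\alpha=1+\epsilon$ \cite{LW16}
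 & $n^2/(\alpha\log n)^{C}$\\
\hline
\end{tabular}
\caption{One-pass space in bits for an $\alpha$-approximation, with
$p\in(0,\infty)\setminus2\Z$. In the last column $\alpha$ may grow with $n$.}
\label{tab:results}
\end{table}

Our matrices, unlike those of \cite{LW16}, do not have $O(1)$ non-zero entries in
each row and column. They do not arrive in row order, and our proof is limited to
one pass. We have not optimized $C(p)$.

\subsubsection*{Technical Overview}
\noindent\textbf{Simulating cancellation.} Suppose that two players hold matrices
$L_+$ and $L_-$, that $\|L_++L_-\|_p$ is hard to estimate, and that $p>2$. Let $H$
be a $q\times q$ Hadamard matrix and let $B_\pm=(\one\one^T\pm H)/2$. These are
$0/1$ matrices with disjoint supports, so the players can insert
\[
L_+\otimes B_++L_-\otimes B_-
=\tfrac12(L_++L_-)\otimes\one\one^T+\tfrac12(L_+-L_-)\otimes H
\]
without touching an entry twice. As $\|\one\one^T\|_p=q$ and
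$\|H\|_p=q^{1/2+1/p}$, the first term dominates for large $q$. Using a linear
code, we extend this to $T$ summands and all $p\ne2$, with $q$ polynomial in $T$
and in the accuracy required. It then suffices to prove that the norm of a sum is
hard to estimate, provided that both the number of summands and their entries are
polylogarithmic.

\medskip
\noindent\textbf{A short hard sum.} Each of $t=O(\log^2n)$ players subtracts an
independent $m\times m$ Gaussian matrix. A last player adds these matrices back,
together with a little fresh noise and a signal
$Z=m^{-1/2}\sum_a\lambda_au_av_a^T$, where $u_a,v_a$ are Gaussian vectors. The
weights $\lambda_a$ come from one of two distributions whose first
$k\approx\log n$ moments agree but whose absolute $p$-th moments are far apart.
This is the only step that needs $p\notin2\Z$ rather than just $p\neq2$.

We change the distribution of one weight at a time. The acceptance probability is
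a smooth function $\Phi$ of that weight, and by Taylor's theorem it is enough to
bound $\Phi^{(k)}$. Given the messages, the matrix masking $Z$ is a sum of $t$
independent terms, and we place one derivative on each of $k$ of them. When the
messages have $S$ bits, each derivative gains a factor of about $(S/m^2)^{1/4}$.

The main difficulty is that this gain comes from averaging over $u_a$ and $v_a$,
and for a non-zero weight the last player's input depends on these vectors. We
remove the dependence by repeated Gaussian integration by parts. Each step uses up
one more player, does not raise the degree of the polynomial being averaged, and
halves a Hilbert--Schmidt measure of its size. After $O(k\log m)$ steps the
remainder is negligible.

\medskip
\noindent\textbf{Relation to earlier techniques.} Cancelling random increments at
the end of a stream is the standard way to turn turnstile algorithms into linear
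sketches, and we take from that work the conditioning on the sequence of memory
states \cite{LNW14b,HLY,JLY}. Those reductions use at least polynomially many
increments, which is too many here, and we never extract a sketch. Yang's
sketching bound \cite{Yang} already combines moment-matched spectra, Gaussian
smoothing, Fisher information and integration by parts, in that case on the
orthogonal group. Obtaining moment-matched priors by duality with polynomial
approximation is a standard method in statistics \cite{LNS,CL}, and the even and
odd binomial distributions of \cite{LW16} are also a moment-matched pair.
Replacing one summand at a time is Lindeberg's method. Spreading derivatives over
the factors of a convolution appears in \cite{BCG}, bounds on Fisher information
in terms of message length appear in \cite{BHO}, and the covariance identity
\eqref{eq:cov} is a basic tool of the Malliavin--Stein method \cite{NP}. The main
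new ingredients are Lemmas~\ref{lem:gadget} and~\ref{lem:deriv}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation}
Logarithms are to base $2$, $[n]=\{1,\dots,n\}$, and $\one$ is the all-ones
vector. We identify $\R^{m\times m}$ with $\R^{m^2}$ through
$\langle X,Y\rangle=\tr(X^TY)$. A standard Gaussian vector or matrix has
independent $N(0,1)$ entries. We write $f\simeq g$ if $f/g$ lies between two
positive constants.

\paragraph{Singular values and matrix norms}
We write $\|A\|_F=\|A\|_2$ and $\|A\|_{op}=\|A\|_\infty=\sigma_1(A)$. For
$p\in(0,\infty]$ let $\bar p=\min\{p,1\}$. Then $\|\cdot\|_p^{\bar p}$ is
subadditive (see \cite{McC} for $p<1$), so
\begin{equation}\label{eq:tri}
\|A_1+\dots+A_s\|_p\le s^{1/\bar p}\max_i\|A_i\|_p .
\end{equation}
Also $\|A\otimes B\|_p=\|A\|_p\|B\|_p$, and $\|A\|_p\le m^{1/p}\|A\|_{op}$ if $A$
has rank at most $m$.

\paragraph{Random matrices}
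We use two standard estimates.
\begin{itemize}
\item[(R1)] With probability at least $1-2e^{-s^2/2}$, all singular values of an
$m\times r$ standard Gaussian matrix with $r\le m$ lie within $\sqrt r+s$ of
$\sqrt m$ \cite[Theorem II.13]{DS}.
\item[(R2)] If an $m\times m$ matrix has independent entries $x$ with
$\E e^{sx}\le e^{s^2\sigma^2/2}$ for all real $s$, then its operator norm is
$O(\sigma\sqrt m)$ with probability at least $1-2e^{-m}$
\cite[Theorem 4.4.5]{Ver}.
\end{itemize}

\paragraph{Communication complexity}
In an \emph{$S$-bit protocol}, players $1,\dots,t$ speak once each, in this order.
Each writes $S$ bits, which depend on that player's input and the earlier
messages. Player $t+1$ then accepts or rejects, based on its own input and all
the messages. The players may share unlimited randomness that is independent of
the inputs. All maps are measurable. A streaming algorithm with $S$ bits of space
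gives such a protocol, in which the messages are its memory states.

\paragraph{Gaussian polynomials}
See \cite{Jan,NP} for the following facts. Let $\xi$ be a standard Gaussian
vector. A polynomial $Q(\xi)$ has an orthogonal decomposition $Q=\sum_iQ^{(i)}$
into Hermite components of degree $i$. They satisfy
$(\xi\cdot\nabla-\Delta)Q^{(i)}=iQ^{(i)}$ and
\begin{equation}\label{eq:grad}
\sum_a\|\partial_aQ\|_{L^2}^2=\sum_i i\,\|Q^{(i)}\|_{L^2}^2 .
\end{equation}
Put $\widetilde Q=\sum_{i\ge1}Q^{(i)}/i$, so that
$Q-\E Q=(\xi\cdot\nabla-\Delta)\widetilde Q$. If $F$ is smooth and bounded and its
gradient grows at most polynomially, integration by parts gives
\begin{equation}\label{eq:cov}
\E[FQ]=\E F\cdot\E Q+\E\langle\nabla F,\nabla\widetilde Q\rangle .
\end{equation}
Hypercontractivity states that $\|Q\|_{L^s}\le(s-1)^{D/2}\|Q\|_{L^2}$ when
$s\ge2$ and $\deg Q\le D$. Suppose that $\deg f\le2$ and $\deg g\le4k$, where
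$k\ge1$. Since $\frac1{4k+2}+\frac1{2+1/k}=\frac12$, H\"older's inequality and
hypercontractivity give
\begin{equation}\label{eq:prod}
\|fg\|_{L^2}\le(4k+1)(1+1/k)^{2k}\|f\|_{L^2}\|g\|_{L^2}
\le40k\,\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}

\section{Schatten norms}\label{sec:schatten}
The hard instance depends on a real $\Lambda\ge1$ and integers $m,k,r$ with
$k\ge\max\{16,\log m\}$ and $1\le r\le m/16$. Set
\begin{equation}\label{eq:param}
t=k^2,\qquad \zeta=\frac1{320k\Lambda^2},\qquad R=\frac2\zeta,\qquad
b=\lceil2tR\rceil,\qquad T=(t+1)b^2 .
\end{equation}
Given a distribution $\mu$ on $[-\Lambda,\Lambda]$, draw the following
independently: weights $\lambda_a\sim\mu$ and standard Gaussian vectors
$u_a,v_a\in\R^m$ for $a\in[r]$; and, for $j\in[t]$, an $m\times m$ matrix $X_j$
with independent $N(0,R^2)$ entries and an $m\times m$ standard Gaussian matrix
$G_j$. Define
\[
Z=\frac1{\sqrt m}\sum_{a=1}^r\lambda_au_av_a^T,\qquad
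Y_j=-X_j\quad(j\in[t]),\qquad Y_{t+1}=Z+\sum_{j=1}^t(X_j+G_j).
\]
Player $j$ receives $Y_j$. Call this input distribution $\mathcal D(\mu)$. All our
lower bounds rest on the next theorem, which is proved in
Section~\ref{sec:indist}.

\begin{theorem}\label{thm:indist}
Let $d\in[k]$, and let $\mu_0,\mu_1$ be distributions on $[-\Lambda,\Lambda]$
whose moments of every order less than $d$ agree. If $S\le\zeta^2m^2/8$, then the
acceptance probabilities of any $S$-bit protocol on $\mathcal D(\mu_0)$ and
$\mathcal D(\mu_1)$ differ by at most
\[
6rk^{-d/2}+te^{-\zeta^2m^2/4}.
\]
\end{theorem}

We need two more lemmas, both proved in Section~\ref{sec:lemmas}. The first
supplies the weights, and the second converts sums into insertions.

\begin{lemma}\label{lem:moments}
Let $p\in(0,\infty)\setminus2\Z$, $k\ge1$ and $\beta\ge2$. There are
$\delta\in(0,1]$ with $1/\delta\le(\beta k)^{O_p(1)}$ and distributions
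$\nu_0,\nu_1$ on $[-1,1]$ whose first $k$ moments agree, such that
$\E_{\nu_1}|x|^p\ge\beta\,\E_{\nu_0}|x|^p+\delta$.
\end{lemma}

\begin{lemma}\label{lem:gadget}
Let $p\in(0,\infty]\setminus\{2\}$ and $T\ge2$. There are $q\le T^{O_p(1)}$, a
matrix $B\in\R^{q\times q}$ with $\|B\|_p\ge1$, and matrices
$B_1,\dots,B_T\in\{0,1\}^{q\times q}$ with pairwise disjoint supports, such that
\[
\|B_i-B\|_p\le T^{-1/\bar p}\|B\|_p\qquad\text{for all }i\in[T].
\]
If $p>2$, then $B$ has rank one.
\end{lemma}

We now describe the stream. Index the matrices of Lemma~\ref{lem:gadget} as
$B_{j,i}$ with $j\in[t+1]$ and $i\in[b^2]$. Player $j$ clips the entries of $Y_j$
to $[-b,b]$ and draws matrices $L_{j,1},\dots,L_{j,b^2}\in\{-1,1\}^{m\times m}$,
with all entries independent, so that each has mean $1/b$ times the clipped
matrix. Let
\begin{equation}\label{eq:A}
A=\sum_{j,i}L_{j,i}\otimes B_{j,i},\qquad
A'=\sum_{j,i}\frac{L_{j,i}+\one\one^T}{2}\otimes B_{j,i}.
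\end{equation}
In each sum the terms have disjoint supports. Thus $A$ and $A'$ are $mq\times mq$
matrices with entries in $\{-1,0,1\}$ and $\{0,1\}$ respectively. If each player
in turn lists the non-zero entries of its own terms, the result is an
insertion-only stream for $A$, or for $A'$.

\begin{lemma}\label{lem:instance}
Let $p\in(0,\infty]\setminus\{2\}$ be the exponent used in Lemma~\ref{lem:gadget},
and let $\lambda_1^*\ge\dots\ge\lambda_r^*$ be the values $|\lambda_a|$ in sorted
order. If $m\ge T$ and $m$ exceeds an absolute constant, then with probability at
least $0.99$,
\begin{gather}
\tfrac14\sqrt m\,\lambda_a^*\le\sigma_a(Z)\le4\sqrt m\,\lambda_a^*
\qquad(a\in[r]),\label{eq:Z}\\
\|A-bZ\otimes B\|_p\le c_1kb\,m^{1/2+1/p}\|B\|_p,\label{eq:err}
\end{gather}
where $c_1$ depends only on $p$.
\end{lemma}

\begin{proof}
The failure probabilities below sum to $o(1)$ as $m\to\infty$, uniformly in the
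other parameters, because $t+1\le T\le m$ and $k\ge\log m$.

Write $Z=m^{-1/2}U\diag(\lambda)V^T$, where $U,V$ have columns $u_a,v_a$. By (R1),
all singular values of $U$ and $V$ lie in $[\sqrt m/2,2\sqrt m]$, which gives
\eqref{eq:Z}. Given $\lambda$ and such a $U$, every entry of every $Y_j$ is a
centered Gaussian of variance at most $4\Lambda^2+t(R^2+1)\le(2kR)^2$. Since
$b\ge k\cdot2kR$, no entry is clipped, except with probability
$2(t+1)m^2e^{-k^2/2}$. By (R1) again, $\|X_j\|_{op}\le3R\sqrt m$ for all $j$,
\[
\Big\|\sum_jG_j\Big\|_{op}\le3k\sqrt m,\qquad
\|Y_{t+1}\|_{op}\le4\Lambda\sqrt m+3\sqrt{t(R^2+1)m}.
\]
In particular $\|Y_j\|_{op}\le b\sqrt m$ for all $j\in[t+1]$.

Fix such inputs. By Hoeffding's lemma, (R2) applies with $\sigma=1$ to each
$L_{j,i}-Y_j/b$, so $\|L_{j,i}\|_{op}=O(\sqrt m)$ for all $j,i$. It also applies
with $\sigma^2=t+1$ to
\[
\frac1b\sum_{j,i}\Big(L_{j,i}-\frac{Y_j}b\Big)=\frac1b\sum_{j,i}L_{j,i}-Z-\sum_jG_j .
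\]
Hence $E=b^{-1}\sum_{j,i}L_{j,i}-Z$ satisfies $\|E\|_{op}=O(k\sqrt m)$. Finally,
\[
A-bZ\otimes B=bE\otimes B+\sum_{j,i}L_{j,i}\otimes(B_{j,i}-B).
\]
The first term has Schatten $p$-norm $O(kb\,m^{1/2+1/p})\|B\|_p$. By
\eqref{eq:tri} and Lemma~\ref{lem:gadget}, the sum has Schatten $p$-norm
$O(m^{1/2+1/p})\|B\|_p$. One more use of \eqref{eq:tri} gives \eqref{eq:err}.
\end{proof}

Theorem~\ref{thm:main} follows at once from its decision version.

\begin{theorem}\label{thm:gap}
Let $p\in(0,\infty)\setminus2\Z$. There is $C=C(p)$ such that for all $n\ge2$ and
$\alpha\ge2$ there is a threshold $\tau\ge n^{1/p}$ with the following property.
Any insertion-only algorithm that distinguishes $\|A\|_p\le\tau$ from
$\|A\|_p>\alpha\tau$ for $A\in\{-1,0,1\}^{n\times n}$ uses at least
$\lfloor n^2/(\alpha\log n)^C\rfloor$ bits. If $p<2$, this holds for
$A\in\{0,1\}^{n\times n}$.
\end{theorem}

\begin{proof}
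Call a quantity \emph{moderate} if it is at most $(\alpha\log n)^{O_p(1)}$, with
an exponent that does not depend on $C$. We choose $C$ last. We may assume that
$(\alpha\log n)^C\le n^2$, since otherwise the bound is $0$. Then $n\ge2^{C/2}$,
and every moderate quantity is at most $n^{O_p(1)/C}$. By taking $C$ large, we may
therefore assume that $n$ is large and that each moderate quantity below is at
most any prescribed positive power of $n$.

Let $k=\lceil\log n\rceil$ and $\beta=c_0\alpha^p$, where $c_0=c_0(p)\ge2$ is
fixed below. Take $\delta,\nu_0,\nu_1$ from Lemma~\ref{lem:moments}. Put
$\Lambda=k(\beta/\delta)^{1/p}$, and let $\mu_i$ be the law of $\Lambda x$ for
$x\sim\nu_i$. These choices determine the parameters \eqref{eq:param} and the
dimension $q$ in Lemma~\ref{lem:gadget}. The numbers $1/\delta$, $\Lambda$,
$1/\zeta$, $T$ and $q$ are moderate. Set $m=\lfloor n/q\rfloor$ and
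$r=\lfloor m/16\rfloor$, and pad the matrices \eqref{eq:A} with zeros to dimension
$n$. The hypotheses of Lemma~\ref{lem:instance} hold.

Let $w=\beta^{-1}\E_{\mu_1}|\lambda|^p$. Then $w\ge k^p$ and
$\E_{\mu_0}|\lambda|^p\le w$. Under $\mu_0$, Markov's inequality gives
$\sum_a|\lambda_a|^p\le100rw$ with probability at least $0.99$. Under $\mu_1$, the
variables $|\lambda_a/\Lambda|^p$ lie in $[0,1]$ and have mean at least $\delta$.
Chebyshev's inequality gives $\sum_a|\lambda_a|^p\ge\beta rw/2$ with probability
at least $1-4/(r\delta)\ge0.99$.

Put $\tau_0=b\,w^{1/p}m^{1/2+1/p}\|B\|_p$, and note that
$\tau_0^p\ge m^{1+p/2}\ge n$. The right-hand side of \eqref{eq:err} is at most
$c_1\tau_0$. By \eqref{eq:Z} and $m/32\le r\le m$, the value
$\|bZ\otimes B\|_p$ is at most $4\cdot100^{1/p}\tau_0$ in the first case and at
least $\frac14(\beta/64)^{1/p}\tau_0$ in the second. So by \eqref{eq:tri}, with
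probability at least $0.98$ in each case,
\[
\|A\|_p\le c_2\tau_0\quad\text{under }\mu_0,\qquad
\|A\|_p\ge(c_3\beta^{1/p}-c_1)\tau_0\quad\text{under }\mu_1 .
\]
Here $c_2\ge2$ and $c_3>0$ depend only on $p$. Let $\tau=c_2\tau_0$, and choose
$c_0$ so that $c_3c_0^{1/p}>c_1+c_2$. The second bound then exceeds $\alpha\tau$.

An algorithm with $S$ bits of space now gives an $S$-bit protocol whose acceptance
probabilities on $\mathcal D(\mu_0)$ and $\mathcal D(\mu_1)$ differ by at least
$1/3-0.04>1/4$. Since $k^{-k/2}\le4^{-k}\le m^{-2}$, the bound of
Theorem~\ref{thm:indist} with $d=k$ is at most $6/m+te^{-\zeta^2m^2/4}<1/4$.
Therefore
\[
S>\frac{\zeta^2m^2}8\ge\frac{\zeta^2n^2}{32q^2}.
\]
As $32q^2/\zeta^2$ is moderate, this is the required bound.

Now let $p<2$. The matrix $2A'-A=\one\one^T\otimes\sum_{j,i}B_{j,i}$ has rank at
most $q$ and operator norm at most $mq$. Since $q$ is moderate and $1/p>1/2$, its
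Schatten $p$-norm is at most $mq^{1+1/p}\le m^{1/2+1/p}$. Hence \eqref{eq:err}
holds for $2A'$ in place of $A$, with a larger $c_1$. The same argument applies to
$A'$, with threshold $\tau/2\ge\tau_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:indist}}\label{sec:indist}
Let $X$ be a random $m\times m$ matrix, let $G$ be an independent standard
Gaussian matrix, and let $W=X+G$. Regard $\rho=\E[G\mid W]$ as a vector in
$\R^{m^2}$, and define
\[
J(X)=\E[\rho\rho^T]\in\R^{m^2\times m^2}.
\]
This is the Fisher information matrix of $W$ with respect to translations. The
first lemma below shows that it is small after a short message. The second shows
that a rank-one perturbation then has little effect on any test.

\begin{lemma}\label{lem:fisher}
Let $X$ be a matrix with independent $N(0,R^2)$ entries, conditioned on an event
of probability at least $e^{-h}$. Then $\|J(X)\|_F^2\le2h+m^2/R^2$.
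\end{lemma}

\begin{lemma}\label{lem:deriv}
Let $m,k,\Lambda,t,\zeta$ be as in Section~\ref{sec:schatten}. Let
$X_1,\dots,X_t$ be random matrices with $\|J(X_j)\|_F\le\zeta m$, and let
$G_1,\dots,G_t$ and $u,v\in\R^m$ be standard Gaussian, all independent. For a
measurable $\psi:\R^{m\times m}\to[0,1]$ define
\[
\Phi(\lambda)=\E\,\psi\Big(\frac{\lambda\,uv^T}{\sqrt m}+\sum_{j=1}^t(X_j+G_j)\Big).
\]
Then $\Phi$ is smooth, and $|\Phi^{(d)}(\lambda)|\le3(2d\sqrt\zeta)^d$ for all
$d\in[k]$ and $|\lambda|\le\Lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:indist}]
By averaging over the shared randomness we may assume that the protocol is
deterministic. The sequence $\pi$ of messages is a function of $X_1,\dots,X_t$. It
has the same law in both cases and is independent of all the other variables. The
inputs that produce a given $\pi$ form a product set
$\mathcal A_1\times\dots\times\mathcal A_t$, where $\mathcal A_j$ is the set of
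values of $X_j$ on which player $j$ writes $\pi_j$ after seeing
$\pi_1,\dots,\pi_{j-1}$.

Let $h=3\zeta^2m^2/8$, and call $\pi$ \emph{good} if each $\mathcal A_j$ has
probability at least $e^{-h}$ under the law of $X_j$. Given the earlier messages,
player $j$ has at most $2^S$ possible messages. So $\pi$ fails to be good with
probability at most $t2^Se^{-h}\le te^{-\zeta^2m^2/4}$.

Condition on a good $\pi$. The $X_j$ remain independent, and
Lemma~\ref{lem:fisher} gives
\[
\|J(X_j)\|_F^2\le\tfrac34\zeta^2m^2+\tfrac14\zeta^2m^2=\zeta^2m^2 .
\]
The output is now a function of $Y_{t+1}$ alone. Change the laws of
$\lambda_1,\dots,\lambda_r$ from $\mu_0$ to $\mu_1$ one at a time. In step $a$,
condition on the other $r-1$ terms of $Z$ and absorb them into that function. The
acceptance probability given $\lambda_a=\lambda$ is then a function
$\Phi(\lambda)$ as in Lemma~\ref{lem:deriv}. On $[-\Lambda,\Lambda]$ it differs
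from its Taylor polynomial of degree $d-1$ at $0$ by at most
\[
3(2d\sqrt\zeta)^d\frac{\Lambda^d}{d!}\le3(2e\Lambda\sqrt\zeta)^d
=3\Big(\frac{2e}{\sqrt{320k}}\Big)^d\le3k^{-d/2}.
\]
The Taylor polynomial has the same mean under $\mu_0$ and $\mu_1$. Hence each step
changes the acceptance probability by at most $6k^{-d/2}$. Summing over the $r$
steps and averaging over $\pi$ proves the theorem.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fisher}}
\begin{proof}
Write $J=J(X)$ and $\rho=\rho(W)$. For every $x$, Jensen's inequality gives
$\E\langle x,\rho\rangle^2\le\E\langle x,G\rangle^2=\|x\|_F^2$. So
$0\preceq J\preceq I$, and $\|J\|_F^2\le\tr J=\E\|\rho\|_F^2$.

Let $\varphi_R$ be the density of $N(0,R^2I_{m^2})$. The density of $(W,G)$ at
$(w,g)$ is at most $e^h\varphi_R(w-g)\varphi_1(g)$. Therefore
\[
\E\Big[e^{\langle\rho,G\rangle-\|\rho\|_F^2/2}\,\frac{\varphi_R(W)}{\varphi_R(X)}\Big]
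\le e^h\iint e^{\langle\rho(w),g\rangle-\|\rho(w)\|_F^2/2}
\varphi_1(g)\varphi_R(w)\,dg\,dw=e^h .
\]
We have $\E\langle\rho,G\rangle=\E\|\rho\|_F^2$ and
$\E\|W\|_F^2-\E\|X\|_F^2=m^2$. Taking logarithms and applying Jensen's inequality,
we get $\frac12\E\|\rho\|_F^2-m^2/(2R^2)\le h$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:deriv}}
\begin{proof}
Write $\xi=(u,v)\in\R^{2m}$ and $\theta(\xi)=uv^T/\sqrt m$. Let $W_j=X_j+G_j$ and
$\rho_j=\E[G_j\mid W_j]$, and put
\[
g_j(\xi)=\langle\theta(\xi),\rho_j\rangle,\qquad
\Psi=\psi\Big(\lambda\theta(\xi)+\sum_jW_j\Big).
\]
Thus $g_j$ is a quadratic polynomial in $\xi$ whose coefficients depend only on
$W_j$. We write $\E_W$ for the expectation over $W_1,\dots,W_t$.

\medskip\noindent\emph{Step 1: a formula for the derivative.}
The function $f(z)=\E\psi(z+\sum_jW_j)$ is the convolution of a bounded function
with a Gaussian density. It is smooth, and each of its derivatives is bounded. So
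$\Phi(\lambda)=\E_\xi f(\lambda\theta(\xi))$ may be differentiated under the
expectation. For a fixed matrix $\theta$, shifting $G_j$ by $s_j\theta$ for each
$j\le d$ gives
\[
f\Big(z+\sum_{j\le d}s_j\theta\Big)=\E\Big[\psi\Big(z+\sum_jW_j\Big)
\prod_{j\le d}e^{s_j\langle\theta,G_j\rangle-s_j^2\|\theta\|_F^2/2}\Big].
\]
Differentiate once in each $s_j$ at $0$. The product becomes
$\prod_{j\le d}\langle\theta,G_j\rangle$. Since the pairs $(G_j,W_j)$ are
independent, conditioning on $W_1,\dots,W_t$ replaces each $G_j$ by $\rho_j$.
Hence
\begin{equation}\label{eq:deriv}
\Phi^{(d)}(\lambda)=\E[\Psi Q_d],\qquad\text{where }Q_d=g_1g_2\cdots g_d .
\end{equation}

\medskip\noindent\emph{Step 2: integration by parts.}
For $d<j\le t$ define
\[
Q_j=\lambda\,\langle\nabla g_j,\nabla\widetilde Q_{j-1}\rangle ,
\]
where the gradients and the map $Q\mapsto\widetilde Q$ act on $\xi$. By induction,
$Q_j$ has degree at most $2d\le2k$ in $\xi$. Its coefficients are multilinear in
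$\rho_1,\dots,\rho_j$, so they are square-integrable and depend only on
$W_1,\dots,W_j$.

Fix all $W_i$ with $i\ne j$, which fixes $Q_{j-1}$, and let
$F(\xi)=\E_{W_j}\Psi$. The shift argument of Step 1, applied to $G_j$ alone, shows
that $F$ is smooth and that $\nabla F(\xi)=\lambda\,\E_{W_j}[\Psi\nabla g_j(\xi)]$.
This gradient grows at most linearly. Applying \eqref{eq:cov} and averaging over
the other $W_i$, we obtain
\[
\E[\Psi Q_{j-1}]=\E[\Psi\cdot\E_\xi Q_{j-1}]+\E[\Psi Q_j].
\]
Since $0\le\Psi\le1$, iterating from \eqref{eq:deriv} gives
\begin{equation}\label{eq:telescope}
|\Phi^{(d)}(\lambda)|\le\sum_{j=d}^{t-1}\E_W|\E_\xi Q_j|+\E|Q_t| .
\end{equation}

\medskip\noindent\emph{Step 3: kernels.}
Let $\xi'=(u',v')$ be an independent copy of $\xi$. Define the deterministic
polynomials
\[
\Gamma_j(\xi,\xi')=\E_W[g_j(\xi)g_j(\xi')],\qquad
M_j(\xi,\xi')=\E_W[Q_j(\xi)Q_j(\xi')],
\]
and let $\kappa_j=\|M_j\|_{L^2}^{1/2}$. Then
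\begin{equation}\label{eq:mean}
\E_W|\E_\xi Q_j|\le\big(\E_W(\E_\xi Q_j)^2\big)^{1/2}
=(\E_{\xi,\xi'}M_j)^{1/2}\le\kappa_j .
\end{equation}
The polynomials of degree at most $2k$ in $\xi$ form a space of dimension
$D\le(2m+1)^{2k}\le2^{2k(k+2)}$. Expand $Q_t$ in an orthonormal basis of this
space, and let $\Sigma$ be the second moment matrix of its coefficients. Then
$\E Q_t^2=\tr\Sigma\le\sqrt D\,\|\Sigma\|_F$ and $\|\Sigma\|_F=\|M_t\|_{L^2}$. As
$k(k+2)/2\le k^2-k\le t-d$, it follows that
\begin{equation}\label{eq:rem}
\E|Q_t|\le D^{1/4}\kappa_t\le2^{t-d}\kappa_t .
\end{equation}
Next,
\[
\Gamma_j=\frac1m\sum_{x,y,x',y'\in[m]}J(X_j)_{(x,y),(x',y')}\,u_xv_yu'_{x'}v'_{y'} .
\]
These monomials are orthonormal, so $\|\Gamma_j\|_{L^2}=\|J(X_j)\|_F/m\le\zeta$.
By independence, $M_d=\Gamma_1\cdots\Gamma_d$. H\"older's inequality and
hypercontractivity in degree $4$ give
\begin{equation}\label{eq:start}
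\kappa_d^2\le\prod_{j\le d}\|\Gamma_j\|_{L^{2d}}\le\big((2d)^2\zeta\big)^d .
\end{equation}

\medskip\noindent\emph{Step 4: contraction.}
We claim that $\kappa_j\le\kappa_{j-1}/2$ for $d<j\le t$. Let
$N(\xi,\xi')=\E_W[\widetilde Q_{j-1}(\xi)\widetilde Q_{j-1}(\xi')]$, and write
$\partial_a$ and $\partial'_c$ for derivatives in $\xi_a$ and $\xi'_c$. Because
$W_j$ is independent of $W_1,\dots,W_{j-1}$,
\[
M_j=\lambda^2\sum_{a,c}(\partial_a\partial'_c\Gamma_j)(\partial_a\partial'_cN).
\]
The first factors have degree at most $2$, and the second have degree at most
$4k$. Apply the Cauchy--Schwarz inequality pointwise, and then \eqref{eq:prod} to
each of the resulting products:
\begin{align*}
\|M_j\|_{L^2}^2
&\le\lambda^4\,\E\Big[\sum_{a,c}(\partial_a\partial'_c\Gamma_j)^2\cdot
\sum_{a,c}(\partial_a\partial'_cN)^2\Big]\\
&\le\Lambda^4(40k)^2\Big(\sum_{a,c}\|\partial_a\partial'_c\Gamma_j\|_{L^2}^2\Big)
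\Big(\sum_{a,c}\|\partial_a\partial'_cN\|_{L^2}^2\Big).
\end{align*}
We evaluate both sums by using \eqref{eq:grad} in $\xi$ and in $\xi'$. The
polynomial $\Gamma_j$ has Hermite degree exactly $2$ in each, so the first sum is
$4\|\Gamma_j\|_{L^2}^2\le4\zeta^2$. Let $M^{(i,i')}$ be the component of $M_{j-1}$
of Hermite degree $i$ in $\xi$ and $i'$ in $\xi'$. Then
$N=\sum_{i,i'\ge1}M^{(i,i')}/(ii')$, so the second sum is
\[
\sum_{i,i'\ge1}\frac{\|M^{(i,i')}\|_{L^2}^2}{ii'}\le\|M_{j-1}\|_{L^2}^2 .
\]
Thus $\|M_j\|_{L^2}\le80k\Lambda^2\zeta\,\|M_{j-1}\|_{L^2}=\frac14\|M_{j-1}\|_{L^2}$,
which is the claim.

Substituting \eqref{eq:mean}, \eqref{eq:rem} and the claim into
\eqref{eq:telescope} gives $|\Phi^{(d)}(\lambda)|\le2\kappa_d+\kappa_d$. The lemma
now follows from \eqref{eq:start}.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:moments} and~\ref{lem:gadget}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
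Let $s=p/2$ and $\ell=\lfloor s\rfloor$, so that $\ell<s<\ell+1$. Define
\[
\gamma=\big(4\beta(\ell+1)^{s+1}\big)^{-\frac1{s-\ell}},\qquad
h=\big(8\beta(2k^2)^{\ell+1}\big)^{-\frac1{\ell+1-s}},\qquad
\delta=\frac{\gamma^\ell h^s}{4(\ell+2)} .
\]
Then $\gamma\le1/(\ell+1)$, $h\le1$, and $1\le1/\delta\le(\beta k)^{O_p(1)}$. We
first show that no polynomial $P$ of degree at most $k$ satisfies
\begin{equation}\label{eq:sandwich}
y^s-\delta\le P(y)\le\beta y^s+\delta\qquad\text{for all }y\in[0,1].
\end{equation}
Such a $P$ would have $|P|\le2\beta$ on $[0,1]$. Markov's polynomial inequality
states that $\max_{[0,1]}|P'|\le2k^2\max_{[0,1]}|P|$ for every polynomial of
degree at most $k$. Iterating it gives $|P^{(\ell+1)}|\le2\beta(2k^2)^{\ell+1}$ on
$[0,1]$. Interpolate $P$ at the nodes $y_i=i\gamma h\in[0,h]$ for
$0\le i\le\ell$. At each node, $|P(y_i)|\le\beta((\ell+1)\gamma h)^s+\delta$. At
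the point $h$, each Lagrange basis polynomial has absolute value at most
$\gamma^{-\ell}$. The interpolation formula with remainder yields
\[
P(h)\le(\ell+1)\gamma^{-\ell}\big(\beta((\ell+1)\gamma h)^s+\delta\big)
+2\beta(2k^2)^{\ell+1}h^{\ell+1}
=\frac{h^s}2+(\ell+1)\gamma^{-\ell}\delta .
\]
Together with $P(h)\ge h^s-\delta$, this gives
$h^s/2\le(\ell+2)\gamma^{-\ell}\delta=h^s/4$, a contradiction.

Let $\mathcal C\subset C[0,1]$ be the set of functions that satisfy both
inequalities in \eqref{eq:sandwich} strictly. It is non-empty, open and convex,
and it contains no polynomial of degree at most $k$. By the Hahn--Banach and Riesz
theorems, there is a non-zero signed measure $\omega$ that annihilates these
polynomials and has $\int f\,d\omega\ge0$ on the closure of $\mathcal C$. Since
$\omega$ annihilates constants, we may scale it so that
$\omega=\omega_1-\omega_0$ for mutually singular probability measures
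$\omega_0,\omega_1$.

Take a Borel set of $\omega_1$-measure $1$ and $\omega_0$-measure $0$. Let $f^*$
equal $y^s-\delta$ on this set and $\beta y^s+\delta$ elsewhere. Approximate $f^*$
in $L^1(\omega_0+\omega_1)$ by continuous functions, and clip these to the range
in \eqref{eq:sandwich}. This shows that $\int f^*d\omega\ge0$, that is,
\[
\E_{\omega_1}y^s\ge\beta\,\E_{\omega_0}y^s+2\delta .
\]
Let $\nu_i$ be the law of $x=\pm\sqrt y$, with $y\sim\omega_i$ and an independent
uniform sign. The odd moments of both laws vanish, their even moments agree up to
order $2k$, and $|x|^p=y^s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Let $\ell=\lceil\log T\rceil$ and $\chi=|1/p-1/2|>0$. Let $N$ be the least integer
with
\[
N\ge8(\ell+1)\qquad\text{and}\qquad\chi N/4\ge(2\ell+1)/\bar p .
\]
Then $q=2^N\le T^{O_p(1)}$. Index rows and columns by $\F_2^N$. For $c\in\F_2^N$
of Hamming weight $|c|$, define
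\[
H_c(x,y)=(-1)^{\sum_ic_ix_iy_i}.
\]
The entrywise product of $H_c$ and $H_{c'}$ is $H_{c+c'}$. Moreover, $H_c$ is a
tensor product of $|c|$ Hadamard matrices and $N-|c|$ all-ones matrices, each of
order $2$. It has $2^{|c|}$ non-zero singular values, all equal to $2^{N-|c|/2}$,
so
\begin{equation}\label{eq:Hc}
\|H_c\|_p=2^{N+|c|(1/p-1/2)} .
\end{equation}
Choose $c^1,\dots,c^\ell\in\F_2^N$ so that every non-empty sum of them has weight
in $[N/4,3N/4]$. This is possible, since by Hoeffding's inequality a uniformly
random choice fails with probability at most $2^\ell\cdot2e^{-N/8}<1$. Adding
$\one$ to such a sum keeps its weight in the same interval. For $z\in\F_2^\ell$
define
\[
B_z(x,y)=\frac{1+H_{\one}(x,y)}2\prod_{i=1}^\ell\frac{1+(-1)^{z_i}H_{c^i}(x,y)}2 .
\]
These are $2^\ell\ge T$ matrices with entries in $\{0,1\}$ and pairwise disjoint
supports. Expanding the product gives
\[
B_z=2^{-\ell-1}\Big(H_0+H_{\one}+\sum_c\pm H_c\Big),
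\]
where the sum has $2^{\ell+1}-2$ terms, each with $N/4\le|c|\le3N/4$.

Let $B=2^{-\ell-1}H_{\one}$ if $p<2$, and let $B=2^{-\ell-1}H_0$ if $p>2$. The
latter has rank one, and in both cases $\|B\|_p\ge2^{N-\ell-1}\ge1$. By
\eqref{eq:Hc}, every other term of $B_z$ has Schatten $p$-norm at most
$2^{-\chi N/4}\|B\|_p$. By \eqref{eq:tri},
\[
\|B_z-B\|_p\le2^{(\ell+1)/\bar p-\chi N/4}\|B\|_p\le2^{-\ell/\bar p}\|B\|_p
\le T^{-1/\bar p}\|B\|_p.\qedhere
\]
\end{proof}

\section{General Functions and Applications}\label{sec:app}
The threshold in Theorem~\ref{thm:gap} is large enough that bounded singular
values do not matter. The lower bound therefore depends only on how the function
grows at infinity.

\begin{theorem}\label{thm:general}
Let $f:[0,\infty)\to[0,\infty)$ be bounded on bounded intervals, and suppose that
$f(x)\simeq x^p$ for all large $x$, where $p\in(0,\infty)\setminus2\Z$. Then
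Theorem~\ref{thm:main} holds for $\sum_if(\sigma_i(A))$ in place of $\|A\|_p$,
with $C$ depending on $f$.
\end{theorem}

\begin{proof}
We have $f(x)+1\simeq x^p+1$ on $[0,\infty)$, so
$\sum_if(\sigma_i)+n\simeq\|A\|_p^p+n$. An $\alpha$-approximation to
$\sum_if(\sigma_i)$ thus yields a $c\alpha$-approximation to $\|A\|_p^p+n$, where
$c$ depends on $f$. Let $\alpha'=\max\{2,(2c\alpha)^{1/p}\}$. For any $\tau$ with
$\tau^p\ge n$, this estimate distinguishes $\|A\|_p\le\tau$ from
$\|A\|_p>\alpha'\tau$. Apply Theorem~\ref{thm:gap} with $\alpha'$.
\end{proof}

The case $p=1$ covers the three eigenvalue shrinkers treated in
\cite[Section 7]{LW16}, as well as the M-estimators of linear growth listed there,
such as the Huber loss. It remains to treat the Ky-Fan norms.

\begin{proof}[Proof of Theorem~\ref{thm:kyfan}]
We keep the conventions of the proof of Theorem~\ref{thm:gap}, and build $A$ using
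Lemma~\ref{lem:gadget} with exponent $\infty$. Then $B$ has rank one, so
$\|Z\otimes B\|_{F_K}=\|Z\|_1\|B\|_{op}$ whenever $r\le K$. For such $r$,
Lemma~\ref{lem:instance} and the inequality $\|\cdot\|_{F_K}\le K\|\cdot\|_{op}$
show that with probability at least $0.99$,
\begin{equation}\label{eq:kyfan}
\frac14\sum_a|\lambda_a|-c_1kK\le\frac{\|A\|_{F_K}}{b\sqrt m\,\|B\|_{op}}
\le4\sum_a|\lambda_a|+c_1kK .
\end{equation}
Choose $k$, $\beta=c_0\alpha$, $\delta$, $\Lambda$, $\mu_0$, $\mu_1$ and $w\ge k$
as in that proof for $p=1$, and let $m=\lfloor n/q\rfloor$. There are three cases.

Suppose that $K>m/16$. Then $n/K$ is moderate. The Ky-Fan $K$-norm of a
$K\times K$ matrix padded with zeros is its nuclear norm, so the bound follows
from Theorem~\ref{thm:main}.

Suppose that $400/\delta\le K\le m/16$, and take $r=K$. As before,
$\sum_a|\lambda_a|\le100Kw$ under $\mu_0$ and $\sum_a|\lambda_a|\ge\beta Kw/2$
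under $\mu_1$, each with probability at least $0.99$. The middle term of
\eqref{eq:kyfan} is then at most $(400+c_1)Kw$ in the first case and at least
$(\beta/8-c_1)Kw$ in the second. For a large absolute constant $c_0$, the ratio
exceeds $\alpha$. Theorem~\ref{thm:indist} with $d=k$ gives $S>\zeta^2m^2/8$.

Finally, suppose that $K<400/\delta$, so that $K$ is moderate. Take instead $r=1$
and $\Lambda=8(c_1+1)\alpha kK$, and let $\mu_0,\mu_1$ be the point masses at $0$
and $\Lambda$. Redefine the parameters \eqref{eq:param}, $q$ and $m$ from this
moderate $\Lambda$. By \eqref{eq:kyfan}, the two cases differ by a factor greater
than $\alpha$. Theorem~\ref{thm:indist} applies with $d=1$, and its bound
$6/\sqrt k+te^{-\zeta^2m^2/4}$ is less than $1/4$ for large $n$. Again
$S>\zeta^2m^2/8$.

In the last two cases $q/\zeta$ is moderate, which completes the proof.
\end{proof}

\end{document}
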